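\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\FF{\mathbb{F}}
\newcommand\AAA{\mathbb{A}}
\newcommand\Bb{\boldsymbol{B}}
\newcommand\Uc{\mathcal{U}}
\newcommand\Ec{\mathcal{E}}
\newcommand\Nc{\mathcal{N}}
\newcommand\Lc{\mathcal{L}}
\newcommand\dd{\mathsf{d}}
\newcommand\gb{\mathbf{g}}
\newcommand\ddd{\,\mathrm{d}}
\newcommand\fin{\mathrm{fin}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Manin's conjecture in arbitrary Picard rank]
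{Manin's conjecture in arbitrary Picard rank:\\ rational and integral points on ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove Manin's conjecture, with the predicted constant, for rational and for integral points on a class of split rational surfaces over $\QQ$ of unbounded Picard rank. The class contains surfaces with no action of a positive-dimensional group, such as a quadric blown up in arbitrarily many points of a conic, and every tree occurs as a Clemens complex. Each ruling lets us count the points whose multi-height lies in a half-space, and the conjecture follows when these half-spaces cover the nef cone. The analytic core is an asymptotic formula for linear correlations of localized divisor functions in boxes with one very short side.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

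Manin's conjecture, as refined by Peyre \cite{Pey95}, describes how the number of rational points of bounded anticanonical height grows. Its counterpart for integral points is due to Wilsch \cite{Wil24} and Santens \cite{San23}, building on \cite{CLT10}.

For surfaces, the evidence is of two kinds. Harmonic analysis treats equivariant compactifications of groups, whose Picard rank may be arbitrary \cite{BT98,CLT02,CLT12,San23}. Without a group action, universal torsors and conic bundles have been used for individual del Pezzo surfaces and for families of bounded rank; see \cite{Bre02,BB11} for rational points and \cite{DW24,BD25,BDOW26} for integral points. For conic bundles with many singular fibers, one has lower bounds \cite{FLS18}, and asymptotic formulas for certain heights other than the anticanonical one \cite{FL19}. We know of no earlier proof of either conjecture for a family of surfaces of unbounded Picard rank without a group action.

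This article proves both conjectures for such families by one argument. Its starting point is the work of Bernert, Derenthal, Ortmann, and Wilsch \cite{BDOW26}, who show for a quartic del Pezzo surface that the polytopes in the predicted constant assemble like a jigsaw puzzle. We cut these polytopes in a different way, with one piece for each ruling of the surface, and count the points belonging to each piece.

\subsection{The counting result}

We begin with an example. Let $G\in\ZZ[x_1,x_2]$ be a product of $n\ge2$ pairwise nonproportional linear forms. Represent points of $\PP^1(\QQ)$ by primitive integer vectors, and write $\|\cdot\|$ for the maximum norm.

\begin{theorem}\label{thm:concrete}
The number of $(x,x')\in\PP^1(\QQ)^2$ with
\[
G(x)G(x')\ne0,\qquad \det(x,x')\mid G(x),\qquad \|x\|\,\|x'\|\le B
\]
is asymptotic to $8\alpha_n\prod_p\omega_p\cdot B(\log B)^{n+1}$, where
\begin{align*}
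\alpha_n&=2\int_0^{1/2}\vol\{\delta\in[0,\xi]^n:\delta_1+\dots+\delta_n\le1\}\ddd\xi,\\
\omega_p&=\Big(1-\frac1p\Big)^{n}\int_{\ZZ_p^2\setminus p\ZZ_p^2}\Big(1+\Big(1-\frac1p\Big)v_p(G(x))\Big)\ddd x.
\end{align*}
Moreover, the Manin--Peyre conjecture holds for the rational points on the blow-up of $\PP^1\times\PP^1$ in the $n$ points of the diagonal at which $G$ vanishes.
\end{theorem}

The first statement counts the integral points on this blow-up with respect to the strict transform of the diagonal. The Picard rank is $n+2$, and the identity component of the automorphism group is trivial for $n\ge3$. For $n=3$ we obtain the quintic del Pezzo surface with a line, and $\alpha_3=17/576$ agrees with \cite{BD25}.

Now let $X$ be a smooth projective surface over $\QQ$. By a \emph{ruling} we mean a morphism $\pi\colon X\to\PP^1_\QQ$ with generic fiber $\PP^1$, together with a section $\sigma$, such that all fibers are reduced and all components of the singular geometric fibers are defined over $\QQ$. Write $F$ for the class of a fiber, and call
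\[
\ell=-K_X-\sigma-2F=-(K_{X/\PP^1}+\sigma)
\]
the \emph{class of the ruling}. The ruling is \emph{adapted} to a reduced divisor $D$ if either $D=0$, or $D$ is connected, consists of $\sigma$ and components of fibers, and contains no entire fiber.

Let $\Uc$ be a separated flat model of finite type over $\ZZ$ of $U=X\setminus D$. Let $H$ be the height defined by an adelic metric on $\omega_X(D)^\vee$. For an open subset $V\subset U$, put
\[
N_{\Uc,V,H}(B)=|\{P\in\Uc(\ZZ)\cap V(\QQ):H(P)\le B\}|.
\]
For $D=0$ and a proper model, this counts rational points.

\begin{theorem}\label{thm:main}
Suppose that $X$ has rulings adapted to $D$, with classes $\ell_1,\dots,\ell_k$, such that $a_1\ell_1+\dots+a_k\ell_k$ is effective (possibly zero) for some positive integers $a_i$. Then for every sufficiently small dense open $V$, and all $\Uc$ and $H$,
\begin{equation}\label{eq:manin}
N_{\Uc,V,H}(B)=(c_\infty c_\fin+o(1))B(\log B)^{b-1},
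\end{equation}
with the predicted values of $b$, $c_\infty$, $c_\fin$ recalled in Section~\ref{sec:formula}.
\end{theorem}

\begin{cor}\label{cor:list}
Let $X$ be the blow-up of $X_0$ in any number of distinct rational smooth points of $D_0$, and let $D$ be the strict transform of $D_0$. Then \eqref{eq:manin} holds for $(X,D)$ and for $(X,0)$ in the following cases, where all curves are defined over $\QQ$.
\begin{enumerate}
\item[(a)] $X_0=\PP^1\times\PP^1$, and $D_0$ is the diagonal.
\item[(b)] $X_0=\FF_1$, and $D_0$ is a section of self-intersection $1$.
\item[(c)] $X_0=\FF_k$, and $D_0$ consists of a section of self-intersection $-k$ and at most $k$ fibers, each of these fibers containing a blown-up point.
\item[(d)] $X_0=\PP^1\times\PP^1$, and $D_0$ consists of two intersecting lines, each containing a blown-up point.
\item[(e)] $X_0=\PP^2$, and $D_0$ consists of two lines, one of which contains exactly two blown-up points.
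\end{enumerate}
It also holds if $X$ arises from $\FF_k$ by at most $k+1$ successive blow-ups of rational smooth points of fibers off a section of self-intersection $-k$, for every $D$ to which this ruling is adapted.
\end{cor}

In the last family, the dual graph of $D$ can be any tree. The surface of \cite{BDOW26} arises from the smallest member of (e) by three blow-ups in nodes of the boundary, which change neither $U$ nor the log anticanonical class.

Cheltsov and Rubinstein \cite{CR15} call a simple normal crossings pair $(X,\sum D_i)$ \emph{strongly asymptotically log del Pezzo} if $-K_X-\sum(1-\beta_i)D_i$ is ample for all small $\beta_i>0$. We call it \emph{split} if $X$ is obtained from $\PP^2_\QQ$ or $\FF_{k,\QQ}$ by blowing up rational points and the $D_i$ are defined over $\QQ$.

\begin{cor}\label{cor:class}
Let $(X,D)$ be a split strongly asymptotically log del Pezzo pair such that $-K_X-D$ is big and $D\neq0$ consists of negative curves. Then \eqref{eq:manin} holds, unless $(X,D)$ is the plane blown up in at least five points of a smooth boundary conic, or in at least three points on each of two boundary lines.
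\end{cor}

The two exceptional families remain open; for them we obtain lower bounds of the predicted order. Unlike \cite{BDOW26}, we work only over $\QQ$, and our method gives no explicit error term. Entire fibers in $D$ are excluded because they lead to divisor correlations with \emph{fixed} shifts, whose asymptotics are unknown for three or more factors.

\subsection{The expected formula}\label{sec:formula}

Let $\Bb$ run over the faces of maximal dimension of the Clemens complex of $D$. Thus $\Bb=\emptyset$ if $D=0$, $\Bb=\{\sigma\}$ if $D=\sigma$, and otherwise $\Bb$ is an \emph{edge}, that is, a pair of intersecting components. Put $h=-K_X-D$, $W=(\Pic X)_\RR^\vee$, and
\begin{align*}
W_{\Bb}&=\{y\in W:y(E)=0\text{ for all components $E\notin\Bb$ of $D$}\},\\
\Pi_{\Bb}&=\{y\in W_{\Bb}\cap\Eff(X)^\vee:y(h)=1\}.
\end{align*}
The dimension of $W_{\Bb}$ is $b=\rk\Pic U+|\Bb|$. Let $\mu_{\Bb}$ be the measure on the hyperplane $y(h)=1$ for which $\mathrm d\mu_{\Bb}\ddd y(h)$ gives covolume $1$ to the lattice $W_{\Bb}\cap(\Pic X)^\vee$. The constants predicted in \cite{Pey95,Wil24,San23} (see also \cite[\S1.2]{BDOW26}) are
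\[
c_\infty=\sum_{\Bb}\mu_{\Bb}(\Pi_{\Bb})\,\tau_{\Bb},\qquad
c_\fin=\prod_p\Big(1-\frac1p\Big)^{\rk\Pic U}\tau_p(\Uc(\ZZ_p)),
\]
with the Tamagawa volumes written out in Section~\ref{sec:tamagawa}.

Choose heights $H_L$ depending multiplicatively on $L\in\Pic X$, and define $y(P)\in W$ by $y(P)(L)=\log H_L(P)/\log B$. Theorem~\ref{thm:main} follows from the next result, which is in the spirit of Peyre's ``all the heights'' \cite{Pey21} and needs no positivity hypothesis.

\begin{theorem}\label{thm:half}
Fix a ruling adapted to $D$, with class $\ell$, and any height $H_\ell$ for this class. Let $V$ be a dense open subset disjoint from $\sigma$ and the singular fibers, and let $\Pi_{\Bb}^\ell=\{y\in\Pi_{\Bb}:y(\ell)\ge0\}$. For every continuous function $\varphi$ on $W$,
\[
\sum_{\substack{P\in\Uc(\ZZ)\cap V(\QQ)\\H(P)\le B,\ H_\ell(P)\ge1}}\varphi(y(P))
=\Big(c_\fin\sum_{\Bb}\tau_{\Bb}\int_{\Pi_{\Bb}^\ell}\varphi\ddd\mu_{\Bb}+o(1)\Big)B(\log B)^{b-1}.
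\]
In particular, $N_{\Uc,V,H}(B)\gg B(\log B)^{b-1}$ if $\Uc(\ZZ_p)\ne\emptyset$ for all $p$.
\end{theorem}

\subsection{Overview of the proof}

In Section~\ref{sec:fibers}, we sort the points of a fiber by their intersection multiplicities with $\sigma$ and the components of the singular fibers. Each class is a sifted arithmetic progression of length about $H_\ell$. In Section~\ref{sec:expected}, we deduce all other results from Theorem~\ref{thm:half}. Summing over the fibers of a conic bundle is the approach of \cite{FLS18}, and dividing the points between two fibrations is an idea used in \cite{BB11}.

The sum over the fibers is a correlation of localized divisor functions along arbitrarily many binary linear forms. If $D$ is reducible, it runs over boxes with one side as short as $B^\varepsilon$. We evaluate it in Section~\ref{sec:divisor}. For boxes with comparable sides, results of this kind are due to Matthiesen \cite{Mat12,Mat20}, and the underlying method of Green, Tao, and Ziegler was applied to conic bundles in \cite{BMS14}. For thin boxes and the unlocalized divisor functions, they are due to Matom\"aki, Radziwi\l\l, Shao, Tao, and Ter\"av\"ainen \cite{MRSTT}. We follow their strategy and use their type II inverse theorem. Section~\ref{sec:main} completes the proof of Theorem~\ref{thm:half}.

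\subsection{Notation and conventions}

We write $\Lc=\log B$, and $\dd_m$ for the $m$-fold divisor function, with $\dd_0$ the indicator function of $1$. Adelic metrics are smooth, and Haar measures satisfy $\vol(\ZZ_p)=1$. Implied constants may depend on the geometric data, the model, and the metrics. The notation $|\sum_{n\in I}a_n|^*$ stands for the supremum of $|\sum_{n\in I'}a_n|$ over all arithmetic progressions $I'\subset I$.

\section{Passage to the fibers}\label{sec:fibers}

Fix a ruling adapted to $D$. Choose $\Sigma=\{s_1,\dots,s_r\}\subset\PP^1(\QQ)$, with $r\ge2$, containing the images of the singular fibers. Let $\Ec_l$ be the set of components of the fiber over $s_l$, let $\Ec=\{\sigma\}\cup\bigcup_l\Ec_l$, and let $V_0$ be the complement of these curves. They generate $\Pic X$, the only relations being the equivalence of the fibers.

Let $I_l\subset\Ec_l$ be the nonempty set of components outside $D$, and put
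\[
m_l=|I_l|,\qquad I=\bigcup_lI_l,\qquad M=\sum_l(m_l-1),\qquad J=\{l:I_l\ne\Ec_l\}.
\]
Then $\Pic U$ is free, of rank $M+2$ if $D=0$ and $M+1$ otherwise. Hence $b=M+2$ if $J=\emptyset$, and $b=M+3$ otherwise.

\subsection{Coordinates}

A reduced singular fiber is a tree of rational curves whose leaves are $(-1)$-curves. Root it at the component meeting $\sigma$. Successively contracting leaves other than the roots turns $X$ into a $\PP^1$-bundle. We call $(s,t)$ \emph{affine coordinates} if $s$ is a coordinate on $\PP^1$ with pole in $\Sigma$ and $(\pi,t)\colon V_0\to(\PP^1\setminus\Sigma)\times\AAA^1$ is an isomorphism. Two choices of $t$ are related by $t'=A(s)t+C(s)$, with $A$ invertible and $C$ regular off $\Sigma$.

Choose $s$ vanishing at $s_l$. Trivializing the complement of $\sigma$ in the $\PP^1$-bundle over the affine $s$-line gives a function $t_E$ for the root $E\in\Ec_l$. A child $E'$ of a component $E$ arises by blowing up a point $s=0$, $t_E=\gamma_{E'}$, and we put $t_{E'}=(t_E-\gamma_{E'})/s$. Thus $X$ is covered by finitely many charts, each with affine coordinates $(s,t)$ such that the following are local coordinates:
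\begin{enumerate}
\item[(i)] $(s,t)$, away from $\sigma$ and the nodes of the fibers, with $t=t_E$;
\item[(ii)] $(s,1/t)$ along $\sigma$, with $t=t_E$ for a root $E$;
\item[(iii)] $(s/t,t)$ at the node between $E$ and its child $E'$, with $t=t_E-\gamma_{E'}$. Here $E=\{s/t=0\}$ and $E'=\{t=0\}$.
\end{enumerate}

\subsection{Discs in the fibers}

Choose adelic metrics on $\omega_{\PP^1}$ and on the $\mathcal O(E)$, with $\lambda_{E,v}=-\log\|1_E\|_v\ge0$ for $E\in\Ec$. Together with the given metric, they induce one on $\omega_X$. For affine coordinates $(s,t)$, put $\omega=\mathrm ds\wedge\mathrm dt$, and define on $V_0(\QQ_v)$
\[
H_v=\|\omega\otimes1_D\|_v,\qquad \varrho_v=\frac{\|\omega\|_v\,\|1_\sigma\|_v}{\|\mathrm ds\|_v}.
\]
On $V_0(\QQ)$ we have $\prod_vH_v=H$ and $\prod_v\varrho_v\asymp H_\ell$. Writing $-\operatorname{div}\omega-D=\sum_{E\in\Ec} h_EE$, we have $H_v\asymp\exp(\sum h_E\lambda_{E,v})$. Here $h_\sigma=2$ if $D=0$, and $h_\sigma=1$ otherwise.

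\begin{lemma}\label{lem:disc}
There are finitely many regular functions $c_i$ on $\PP^1\setminus\Sigma$ such that $\min_i|t-c_i(s)|_v\ll_v\varrho_v$ on $V_0(\QQ_v)$, for every place $v$.
\end{lemma}

\begin{proof}
Changing $s$ does not affect $\varrho_v$, and replacing $t$ by $At+C$ multiplies it by $|A|_v$. In the affine coordinates of a chart, and on compact subsets of this chart, we have $\varrho_v\asymp1$ in case (i) and $\varrho_v\asymp|t|_v$ in cases (ii) and (iii). So $|t|_v\ll\varrho_v$ in each case. Since $X(\QQ_v)$ is compact, the functions $-C/A$ have the required property.
\end{proof}

Write $s=x_1/x_2$, and let $L_l(x)$ be a primitive integral linear form vanishing at $s_l$. Fix a finite set $S$ of primes outside which the blow-ups and charts spread out, the $s_l$ remain distinct, the metrics are the model metrics, and $\Uc$ is the complement of the closure of $D$. We take $S$ large enough for all of our finitely many coordinate systems. For $p\notin S$ and primitive $x\in\ZZ_p^2$, the intersection multiplicities $e_E=\lambda_{E,p}/\log p$ of a point above $x$ satisfy
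\begin{equation}\label{eq:mult}
\sum_{E\in\Ec_l}e_E=v_p(L_l(x))\qquad(1\le l\le r).
\end{equation}
The point lies in $\Uc(\ZZ_p)$ if and only if $e_E=0$ for all $E\subset D$.

\begin{lemma}\label{lem:good}
Let $p\notin S$, fix $s\notin\Sigma$, and let $e\in\ZZ_{\ge0}^{\Ec}$ satisfy \eqref{eq:mult}. The set of $t\in\QQ_p$ with multiplicities $e$ is empty unless the curves with $e_E>0$ have a common point. If they do, $\varrho_p$ is constant on this set, which is a disc of radius $\varrho_p$ with $k(e)$ maximal proper subdiscs removed. The number $k(e)$ depends only on the support of $e$, and $k(0)=0$.
\end{lemma}

\begin{proof}
The support of $e$ determines the stratum to which the point reduces, and we use the corresponding chart. If $e=0$, the condition is $t\in\ZZ_p$. If the support is one vertical curve $E$, it is $t\in\ZZ_p$ and $t\not\equiv\gamma_{E'}\pmod p$ for the children $E'$ of $E$. If $e_\sigma>0$, it is $|t|_p=p^{e_\sigma}$. At a node as in (iii), it is $|t|_p=p^{-e_{E'}}$. For $p\notin S$, the estimates for $\varrho_p$ in the previous proof are equalities.
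\end{proof}

Put $\theta_p(e)=1-k(e)/p$ if the set is nonempty, and $\theta_p(e)=0$ otherwise.

\section{The expected asymptotic formula}\label{sec:expected}

\subsection{Tamagawa measures}\label{sec:tamagawa}

The Tamagawa measure on $U(\QQ_v)$ is $\tau_v=\mathrm ds\ddd t/H_v$. For an integrable function $f$ on $\QQ_p$,
\begin{equation}\label{eq:cone}
\int_{\ZZ_p^2\setminus p\ZZ_p^2}f(x_1/x_2)\,|x_2|_p^{-2}\ddd x=\Big(1-\frac1p\Big)\int_{\QQ_p}f(s)\ddd s.
\end{equation}
For $p\notin S$ we have $\|\mathrm ds\|_p=|x_2|_p^{-2}$, so that on $\Uc(\ZZ_p)$
\begin{equation}\label{eq:radius}
\varrho_p=H_p\,p^{-e_\sigma}|x_2|_p^2.
\end{equation}
Lemma~\ref{lem:good} therefore gives
\begin{equation}\label{eq:taup}
\Big(1-\frac1p\Big)\tau_p(\Uc(\ZZ_p))=\int_{\ZZ_p^2\setminus p\ZZ_p^2}\sum_e\theta_p(e)p^{-e_\sigma}\ddd x,
\end{equation}
where $e$ satisfies \eqref{eq:mult} and vanishes on the components of $D$.

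The number $\tau_{\Bb}$ is $2^{|\Bb|}$ times the residue measure of the real points of the stratum $Z_{\Bb}=\bigcap_{E\in\Bb}E$; see \cite{CLT10}. If $\Bb$ is an edge, use the chart (ii) or (iii) at $Z_{\Bb}$; otherwise use a chart (ii). For $D\ne0$ we then have $H_\infty\sim\kappa(s)|t|$ on approaching $Z_{\Bb}$. Here $\kappa$ is positive and continuous off $\Sigma$ if $D=\sigma$, and $\kappa(s)=\kappa_0|s|$ for an edge. In the three cases $D=0$, $D=\sigma$, and $\Bb$ an edge,
\begin{equation}\label{eq:tauB}
\tau_{\Bb}=\int\frac{\mathrm ds\ddd t}{H_\infty},\qquad \tau_{\Bb}=2\int\frac{\mathrm ds}{\kappa(s)},\qquad\tau_{\Bb}=\frac4{\kappa_0},
\end{equation}
respectively.

\subsection{The effective cone constant: one piece for each ruling}

\begin{lemma}\label{lem:eff}
Every effective class is a nonnegative combination of $\ell$ and the curves in $\Ec$. Hence
\[
\Pi^\ell_{\Bb}=\{y\in W_{\Bb}:y(h)=1,\ y(\ell)\ge0,\ y(E)\ge0\text{ for all }E\in\Ec\},
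\]
and this is a bounded polytope.
\end{lemma}

\begin{proof}
Let $C\ne\sigma$ be a horizontal integral curve over $\overline\QQ$, and put $\Gamma=C+\sigma+2F$. Then $C-\ell=K_X+\Gamma$, and Riemann--Roch gives
\[
h^0(K_X+\Gamma)\ge p_a(\Gamma)=p_a(C)+C\cdot\sigma+2\,C\cdot F-1\ge1.
\]
So $C-\ell$ is effective. As $\ell\cdot F=1$, the first claim follows by induction on the degree on $F$.

On $\Pi_{\Bb}^\ell$, the identity $h=\ell+2F+\sigma-D$ yields $y(\ell)+y(F)\le1$, because the vertical members of $\Bb$ lie in one fiber. This bounds $y$ on $\ell$ and on the vertical curves, which together span $\Pic X$.
\end{proof}

If $D=0$ or $\sigma\in\Bb$, this polytope has positive measure: take $y(\sigma)$ large compared with $y(F)$. So the last assertion of Theorem~\ref{thm:half} follows from the first. Also, $\ell$ never vanishes identically on $W_{\Bb}$. This is clear if $y(\sigma)$ is a free coordinate. For an edge of type (iii), we have $h_E=-1$ and $h_{E'}=-2$, so $y(\ell)$ changes when $y(E)$ and $y(E')$ vary with constant sum.

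\begin{proof}[Deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:half}]
Let $V$ avoid the sections, the singular fibers, and an effective divisor of class $\sum a_i\ell_i$. Then $\prod H_{\ell_i}^{a_i}\gg1$ on $V(\QQ)$. After rescaling these heights, every point of $V(\QQ)$ satisfies $H_{\ell_i}\ge1$ for some $i$. Likewise $\Pi_{\Bb}=\bigcup_i\Pi_{\Bb}^{\ell_i}$.

Assign each point to the first such $i$. The walls $y(\ell_j)=0$ are $\mu_{\Bb}$-null, so the conditions $H_{\ell_j}<1$ for $j<i$ can be approximated from above and below by continuous functions of $y(P)$. By Theorem~\ref{thm:half}, the points assigned to $i$ contribute the measure of $\Pi_{\Bb}^{\ell_i}\setminus\bigcup_{j<i}\Pi_{\Bb}^{\ell_j}$ for each $\Bb$. These sets partition $\Pi_{\Bb}$.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Let $\sigma_0$ be a section of a $\PP^1$-bundle with $\sigma_0^2=-k$, where $k\in\ZZ$. The anticanonical class of the bundle is $2\sigma_0+(k+2)F$. After blowing up points $P_i$ on $\sigma_0$ and points $Q_j$ off it, the strict transform of $\sigma_0$ defines a ruling with
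\[
\ell=\sigma_0+kF-\sum_jQ_j.
\]
Here all classes are total transforms, and points stand for their exceptional classes.

In (a), the two projections give $\ell_1=F_2-F_1=-\ell_2$. In (b), $\ell$ is the negative section. In (c), with $j$ boundary fibers, $\ell$ is the sum of $\sigma_0+(k-j)F$ and their strict transforms. In (d), the two projections give $\ell_1+\ell_2=D$. In (e), let $Q_1,Q_2$ be the two points. The lines through $Q_i$, with the other boundary line as section, give $\ell_1=Q_1-Q_2=-\ell_2$. All these rulings are adapted to $D$ and to $0$. In the last family, $\ell$ is effective because $h^0(\FF_k,\sigma_0+kF)=k+2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
By the classification in \cite[Theorem~1.4 and \S\S2--3]{CR15}, $(X,D)$ is the blow-up, in distinct smooth boundary points, of one of the following pairs: $\PP^2$ with a line, a conic, or two lines; $\FF_k$ with a section of self-intersection $-k$ and at most one fiber; or a pair as in (a) or (b). The contraction is defined over $\QQ$, since all negative curves are. The plane with a line gives an equivariant compactification of $\mathbb G_a^2$, which is covered by \cite{CLT12}. As the components of $D$ are negative, every other case is in Corollary~\ref{cor:list} or is one of the two exceptions.
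\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concrete}]
Apply case (a). Since $\ell_1+\ell_2=0$, only the sections and singular fibers have to be removed. Blow up the ideal $(\det(x,x'),G(x))$ on $\PP^1_\ZZ\times\PP^1_\ZZ$, and let $\Uc$ be the open subscheme on which the determinant generates it. The class $h$ is $F_1+F_2$, and we use the maximum norms.

By Lemma~\ref{lem:eff}, the first piece of $\Pi_{\{\sigma\}}$ is given by $0\le\delta_i\le\xi\le1/2$ and $\sum\delta_i\le1$, where $\xi=y(F_1)$ and $\delta_i=y(P_i)$. The second piece is symmetric, so the total measure is $\alpha_n$. The residue measure on the diagonal is $\max(1,|s|)^{-2}\ddd s$, so $\tau_{\{\sigma\}}=8$.

Finally, $\tau_p$ is $|\det(x,x')|_p^{-1}$ times the product of the standard measures of mass $1+1/p$ on $\PP^1(\QQ_p)$. Integrating over the $x'$ with $\det(x,x')\mid G(x)$ gives $1+(1-1/p)v_p(G(x))$, which leads to $\omega_p$ by \eqref{eq:cone}.
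\end{proof}

\section{Counting I: Divisor sums in thin boxes}\label{sec:divisor}

This section is independent of the geometry. Let $L_1=x_1$, $L_2=x_2$, $L_3,\dots,L_r$ be primitive integral linear forms that are pairwise nonproportional modulo every prime outside a finite set $S$. Let $I=\bigsqcup_l I_l$, with $m_l=|I_l|\ge1$ and $M=\sum(m_l-1)$. For primitive $x$ with $\prod L_l(x)\ne0$, let $\Nc(x)$ be the set of $n\in\NN^I$ such that $\prod_{i\in I_l}n_i$ is the prime-to-$S$ part of $|L_l(x)|$ for every $l$.

For $p\notin S$, let $\theta_p\colon\ZZ_{\ge0}^I\to[0,1]$ satisfy $\theta_p(0)=1+O(p^{-2})$, and $\theta_p(e)=1+O(p^{-1})$ if $\sum e_i=1$. Put $\theta(n)=\prod_{p\notin S}\theta_p(v_p(n))$.

We also need functions $\vartheta_p$ on $\ZZ_p^2$ supported on the primitive vectors. For $p\in S$ they are arbitrary nonnegative locally constant functions. For $p\notin S$, put $\vartheta_p(x)=\sum_e\theta_p(e)$, summed over the $e$ with $\sum_{i\in I_l}e_i=v_p(L_l(x))$ for all $l$. Since $\int\vartheta_p=1+M/p+O(p^{-2})$, the product
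\[
\mathfrak S=\prod_p\Big(1-\frac1p\Big)^M\int_{\ZZ_p^2}\vartheta_p(x)\ddd x
\]
converges.

\begin{theorem}\label{thm:box}
Fix $\varepsilon>0$ and a continuous function $\varphi$ on $\RR^I$. Let $\mathfrak B$ be an axis-parallel rectangle with sides $R_1,R_2$, where $B^\varepsilon\le R_1\ll R_2\le B^{1/\varepsilon}$. Put $R_l=R_2$ for $l\ge3$, and assume that $|L_l|\asymp R_l$ on $\mathfrak B$ for all $l$, with fixed implied constants. Then, uniformly in $\mathfrak B$,
\[
\sum_{\substack{x\in\mathfrak B\\\text{\rm primitive}}}\prod_{p\in S}\vartheta_p(x)\sum_{n\in\Nc(x)}\theta(n)\,\varphi\Big(\frac{\log n}{\Lc}\Big)
=R_1R_2\Lc^M\Big(\mathfrak S\int_{\prod_l\Delta_l}\varphi+o(1)\Big).
\]
Here $\Delta_l=\{y\in\RR_{\ge0}^{I_l}:\sum y_i=\log R_l/\Lc\}$ carries the Lebesgue measure in all but one of its coordinates.
\end{theorem}

\subsection{An upper bound}

\begin{lemma}\label{lem:NT}
Let $f_1,\dots,f_r\ge0$ be multiplicative, with $f_j(p)\ge1$, $f_j(p^k)\le A^k$, and $f_j(N)\le AN^{\varepsilon_0}$, where $\varepsilon_0>0$ is small in terms of $r$. For each $l$ and each integer $0<|a|\ll R$,
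\[
\sum_{\substack{x\text{ \rm primitive},\ \|x\|\le R\\L_l(x)=a,\ \prod_j L_j(x)\ne0}}\ \prod_{j\ne l}f_j(|L_j(x)|)\ll_AR\exp\Big(\sum_{j\ne l}\sum_{p\le R}\frac{f_j(p)-1}p\Big).
\]
\end{lemma}

\begin{proof}
On the line $L_l=a$, the other forms are linear polynomials in one variable, with coefficients $O(R)$ and bounded contents, which we divide out. Since $x$ is primitive, we may replace $f_j$ by $0$ on the multiples of all primes $p\mid a$ with $p\notin S$.

The discriminant-uniform Nair--Tenenbaum theorem \cite[Theorem~5]{Hen12} bounds the sum by a constant times $R$ times an Euler product over $p\ll R$. Its factor is $O(1)$ for $p\in S$, at most $1$ for the other $p\mid a$, and $1+\sum_{j\ne l}(f_j(p)-1)/p+O(p^{-2})$ for all remaining $p$.
\end{proof}

We use this together with the classical bound
\[
\sum_{a\le R}f_l(a)\ll R\exp\Big(\sum_{p\le R}\frac{f_l(p)-1}p\Big).
\]

\subsection{Functions of the large prime factors}

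A nilsequence on a filtered nilmanifold $G/\Gamma$ is a function $\phi(n)=\Phi(\gb(n)\Gamma)$, with $\Phi$ Lipschitz and $\gb$ a polynomial sequence. We use the quantitative terminology of \cite{GT12a,MSTT}.

\begin{prop}\label{prop:nil}
Fix $\varepsilon>0$, $C\ge2$, and $G/\Gamma$. Let $R^\varepsilon\le Y\le R^{1-\varepsilon}$, and let $g\colon\NN\to[-1,1]$ satisfy $g(pn)=g(n)$ for all $n$ and all primes $p\le R^\varepsilon$. Let $\mathfrak m(g,R)$ be the mean of $g$ on $(R,2R]$. Then, uniformly in $g$ and $Y$ as $R\to\infty$,
\[
\int_{R/C}^{CR}\sup_\phi\Big|\sum_{u<n\le u+Y}(g(n)-\mathfrak m(g,R))\phi(n)\Big|^*\ddd u=o(RY),
\]
where $\phi$ runs over the nilsequences on $G/\Gamma$ of Lipschitz norm at most $1$.
\end{prop}

We need the following case of the type II inverse theorem \cite[Theorem~4.2(ii),(iii)]{MRSTT}. Let $f$ be the Dirichlet convolution of two $1$-bounded sequences, one of them supported in $[R^\eta,R^{\varepsilon/2}]$ for a fixed $\eta>0$. Let $(\log R)^{-A}\le\delta<1/\log R$. Let $\Phi$ have mean zero and Lipschitz norm at most $1/\delta$ on a nilmanifold of bounded degree and dimension and of complexity at most $1/\delta$. Suppose that
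\begin{equation}\label{eq:large}
\Big|\sum_{u<n\le u+Y}f(n)\Phi(\gb_u(n)\Gamma)\Big|^*\ge\delta Y
\end{equation}
for a set of $u\asymp R$ of measure at least $\delta R$. Then for large $R$ the following hold on a subset of measure $\delta^{O(1)}R$, with exponents independent of $A$.
\begin{enumerate}
\item[(N)] If the group is nonabelian with one-dimensional center, and $\Phi$ has a nontrivial central frequency of size at most $1/\delta$, then a nontrivial horizontal character $\chi$ of size $\delta^{-O(1)}$ satisfies $\|\chi\circ\gb_u\|_{C^\infty(u,u+Y]}\ll\delta^{-O(1)}$.
\item[(A)] If $\Phi(\gb_u(n)\Gamma)=e^{2\pi iP_u(n)}$ for polynomials $P_u$, then there are $|T|\le R^{O(1)}$ and $q\ll\delta^{-O(1)}$, independent of $u$, such that $e^{2\pi iP_u(n)}n^{-iT}$ has total variation $\ll\delta^{-O(1)}$ along the residue classes modulo $q$ in $(u,u+Y]$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:nil}]
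Write $L=\log R$. Fix a small $\eta>0$, let $\mathcal P$ be the set of primes in $(R^\eta,R^{\varepsilon/2}]$, and put
\[
\Lambda=\sum_{p\in\mathcal P}\frac1p,\qquad f=\Lambda^{-1}1_{\mathcal P}*g.
\]
Then $f(n)=\Lambda^{-1}g(n)|\{p\in\mathcal P:p\mid n\}|$. By the Tur\'an--Kubilius inequality, $|f-g|$ has mean $O(\Lambda^{-1/2})$ on $n\asymp R$, and this tends to $0$ with $\eta$. Moreover, $f\ll_\eta1$ in this range, and $f(dn)=f(n)$ for $d\le R^\eta$. Put
\[
\Psi(u)=\frac1\Lambda\sum_{R^\eta<u/m\le R^{\varepsilon/2}}\frac{g(m)}{m\log(u/m)}.
\]
It suffices to prove the proposition with $f-\Psi(R)$ in place of $g-\mathfrak m(g,R)$. Indeed, the case of constant $\phi$ then shows that $\Psi(R)=\mathfrak m(g,R)+O(\Lambda^{-1/2})+o(1)$.

\emph{Step 1: progressions.} Let $L^{-A}\le\delta\le1/L$, with $A$ fixed. We claim:
\begin{enumerate}
\item[(a)] For $u\asymp R$ outside a set of measure $o(R)$, the mean of $f$ on every progression in $(u,u+Y]$ with at least $\delta Y$ terms is $\Psi(R)+o(1)$.
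\item[(b)] If $\delta^{-8}R/Y\le|T|\le R^A$, then $\int_{u\asymp R}|\sum_{u<n\le u+Y}f(n)n^{iT}|^*\ddd u\ll\delta RY$.
\end{enumerate}
The proof is the simplest case of the method of \cite{MR16}. Only residue classes $a\bmod q$ with $q\le2/\delta$ matter. Put
\[
S_\beta(u)=\frac1\beta\sum_{\substack{u<n\le e^\beta u\\n\equiv a\ (q)}}f(n)n^{-1+iT},\qquad\beta=\delta^2Y/R.
\]
The sum of $f(n)n^{iT}$ over this class in an interval of length at most $Y$ equals the integral of $S_\beta$ over the interval, up to $O(\delta^2Y)$.

Divide $n$ by $d=(a,q)$, expand in characters $\chi$ modulo $q'=q/d$, and split $\mathcal P$ into $O(L)$ dyadic ranges $p\sim P$. As a function of $\log u$, each piece has a Fourier transform of absolute value at most $|k(\beta t)\mathcal A(t-T)\mathcal M(t-T)|$, where $k(z)=(e^{iz}-1)/(iz)$ and
\[
\mathcal A(t)=\sum_{p\in\mathcal P,\ p\sim P}\frac{\chi(p)}{p^{1+it}},\qquad\mathcal M(t)=\sum_{m\asymp R/(dP)}\frac{g(m)\chi(m)}{m^{1+it}}.
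\]
Both sums are $O(1)$. The Vinogradov--Korobov zero-free region and Siegel's theorem give $\mathcal A(t)\ll L^{-A'}+(1+|t|)^{-1}$ for $|t|\le R^{A'}$ and any fixed $A'$. Since $1/\beta\le R/(dP)$, the mean value theorem shows that the integral of $|\mathcal M|^2$ over any interval of length $1/\beta$ is $O(1)$.

Apply Plancherel's theorem, treating $|t-T|\le T_0$ separately, where $T_0\le L^{O(1)}$. For $\beta\le\beta'\le1$, this gives
\begin{align*}
\int_{u\asymp R}|S_\beta|^2\frac{\mathrm du}u&\ll L^2\big(T_0(\beta T)^{-2}+T_0^{-2}\big)&&\text{if }|T|\ge2T_0,\\
\int_{u\asymp R}|S_\beta-S_{\beta'}|^2\frac{\mathrm du}u&\ll L^2\big(T_0^3\beta'^2+T_0^{-2}\big)&&\text{if }T=0.
\end{align*}
The first bound with $T_0=\delta^{-4}$, combined with Cauchy--Schwarz and summed over the $O(\delta^{-2})$ classes, proves (b).

The second bound, with $T_0=\delta^{-6}$ and $\beta'=\delta^{-15}$, reduces (a) to the estimate $qS_{\beta'}(u)=\Psi(R)+o(1)$. To prove this, sum over $p$ by the Siegel--Walfisz theorem, and remove the condition $(m,q')=1$ by M\"obius inversion. Since $g(jm)=g(m)$ for $j\mid q'$, we get
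\[
qS_{\beta'}(u)=\prod_{p\mid q'}\Big(1-\frac1p\Big)^{-1}\sum_{j\mid q'}\frac{\mu(j)}j\Psi\Big(\frac u{dj}\Big)+o(1).
\]
The definition of $\Psi$ shows that $\Psi(u/(dj))=\Psi(R)+O(L^{-1}\log L)$, and (a) follows.

\emph{Step 2: factorization.} Suppose that the proposition fails for $f-\Psi(R)$. By the Arzel\`a--Ascoli theorem we may fix $\Phi$. Then for a set of $u$ of measure $\gg R$, the sum of $(f(n)-\Psi(R))\Phi(\gb_u(n)\Gamma)$ over some progression in $(u,u+Y]$ has absolute value $\gg Y$.

Let $A_1$ be a large constant, and apply the factorization theorem \cite[Theorem~1.19]{GT12a} as in \cite[\S2]{GT12b}. It gives $L\le Z\le L^{O_{A_1}(1)}$ and a partition of the progression into subprogressions with at least $Z^{-O(1)}Y$ terms. On each of them,
\[
\Phi(\gb_u(n)\Gamma)=c+\Phi'(\gb'_u(n)\Gamma')+O(1/Z).
\]
Here $|c|\le1$, and $\Phi'$ has mean zero and Lipschitz norm $Z^{O(1)}$ on a nilmanifold $G'/\Gamma'$ of complexity $Z^{O(1)}$. The sequence $\gb'_u$ is totally $Z^{-A_1}$-equidistributed on $(u,u+Y]$. The exponents $O(1)$ do not depend on $A_1$.

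By (a), the constants $c$ contribute $o(Y)$ for almost all $u$. By equidistribution, so do the terms $\Psi(R)\Phi'$. Hence $f$ correlates with one of the sequences $\Phi'(\gb'_u(n)\Gamma')$. Up to its mean, $\Phi'$ is a translate of $\Phi$ restricted to a rational subnilmanifold, and the translation can be taken from a net of size $Z^{O(1)}$. By the pigeonhole principle, we may therefore assume that $Z$, $G'/\Gamma'$, and $\Phi'$ do not depend on $u$. We obtain \eqref{eq:large} for $\Phi'$ and $\gb_u'$, with $\delta=Z^{-O(1)}$.

\emph{Step 3: the equidistributed case.} Expand $\Phi'$ into central frequencies and keep one term. If the kernel of its frequency has positive dimension, pass to the quotient by the identity component of this kernel, and repeat (see \cite[\S2]{MSTT}). These operations preserve mean zero, total equidistribution, and \eqref{eq:large}, with polynomial losses. The dimension cannot drop to zero, since the function has mean zero and does not vanish. So we end with a one-dimensional center and a nontrivial frequency.

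If the group is nonabelian, (N) contradicts total equidistribution once $A_1$ is large. If it is abelian, the nilsequence is a multiple of a polynomial phase. Then (A), partial summation, and (b) force $|T|\le Z^{O(1)}R/Y$. So the phase itself has total variation $Z^{O(1)}$ along the classes modulo $q$. It is thus almost constant on a progression with $Z^{-O(1)}Y$ terms, which again contradicts total equidistribution.
\end{proof}

\subsection{Transference}

Given $K$, call $\nu\colon\ZZ\to\RR_{\ge0}$ \emph{$(c,N)$-pseudorandom} if the mean of $\prod_i\nu(\psi_i(u))$ over any cube of side $N^{1/2}$ differs from $1$ by at most $c$. Here $(\psi_i)$ is any system of at most $K$ integral affine-linear forms in at most $K$ variables whose linear parts are nonzero, pairwise nonproportional, and have coefficients bounded by $K$.

Restricted to an interval of prime length $\asymp N$, such a function satisfies the linear forms condition, as in \cite[Proposition~9.8]{GT08}. We combine the generalized von Neumann theorem \cite[Proposition~7.1]{GT10}, whose proof uses only this condition, with the inverse theorem \cite{GTZ12} in its relative form \cite[Theorem~5.1]{DK22}. This gives the following statement, for a $K$ depending only on $L_1,\dots,L_r$.
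\begin{enumerate}
\item[(T)] For every $\eta>0$ there are $c>0$ and a filtered nilmanifold with the following property. Suppose that $N$ is large, that $\nu$ is $(c,N)$-pseudorandom, and that real functions $|f_l|\le\nu$ satisfy $|\sum_{u\in[1,N]^2}\prod_lf_l(L_l(u))|\ge\eta N^2$. Then for each $l$ there is a nilsequence $\phi$ on this nilmanifold, of Lipschitz norm at most $1$, with $|\sum_{|n|\le KN}f_l(n)\phi(n)|^*\ge cN$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
By Lemma~\ref{lem:NT}, the sum is $O(R_1R_2\Lc^M)$ for $\varphi=1$. By the Stone--Weierstrass theorem, we may therefore take $\varphi(y)=\exp(-\sum z_iy_i)$ with fixed $z_i\ge0$. We use parameters $\gamma,w,k$, and take limits in the order $B\to\infty$, $k\to\infty$, $w\to\infty$, $\gamma\to0$.

\emph{Step 1: separating the primes.} Put
\[
f_l(N)=\sum_{\prod_{i\in I_l}n_i=|N|}\ \prod_{i\in I_l}n_i^{-z_i/\Lc}.
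\]
Let $g_l(N)$ be the value of $f_l$ at the part of $N$ composed of primes exceeding $B^{\gamma^2}$, or $0$ if this part exceeds $B^{2/\varepsilon}$. Then $g_l\ll_\gamma1$, and $g_l(pN)=g_l(N)$ for $p\le B^{\gamma^2}$. Let $\mathcal D$ be the set of $d\le B^\gamma$ composed of primes in $(w,B^{\gamma^2}]$, and put
\[
Z_l=\sum_{d\in\mathcal D}\frac{\dd_{m_l-1}(d)}d,\qquad a_{l,d}=\frac{\dd_{m_l-1}(d)}{Z_l},\qquad\nu_l(N)=\sum_{d\in\mathcal D,\ d\mid N}a_{l,d}.
\]

Let $N^\flat$ be the $B^{\gamma^2}$-smooth part of $N$. Apply Lemma~\ref{lem:NT} to the functions $\dd_{m_l}(N)(N^\flat)^{1/(\gamma^2\Lc)}$. It shows that the primitive $x$ with $L_l(x)^\flat>B^\gamma$ for some $l$, weighted by $\prod_j\dd_{m_j}(|L_j(x)|)$, contribute $O(e^{-1/\gamma}R_1R_2\Lc^M)$. Similarly, the functions $\dd_{m_l}(N)\prod_{p\le w}(1+v_p(N))$ show that the $x$ with $p^k\mid L_l(x)$ for some $l$ and some $p\le w$ contribute $O_w(k^{-1}R_1R_2\Lc^M)$. We discard this second set.

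For $x$ outside the first set, the summand in the theorem is
\begin{equation}\label{eq:summand}
(1+O(\gamma))\,\Theta(x)\prod_{p\le w}\vartheta_p(x)\prod_lZ_l\,\nu_l(L_l(x))\,g_l(L_l(x)).
\end{equation}
Here $\Theta(x)\in[0,1]$ accounts for primitivity and for the weights $\theta_p$ at the primes $p>w$. It satisfies
\begin{equation}\label{eq:Theta}
1-\Theta(x)\ll\sum_{p>w}\Big(\frac1{p^2}+1_{p\mid x}+\sum_l\Big(1_{p^2\mid L_l(x)}+\frac{1_{p\mid L_l(x)}}p\Big)\Big).
\end{equation}
The expression \eqref{eq:summand} vanishes for imprimitive $x$ and is always $O(\prod_j\dd_{m_j}(|L_j(x)|))$. So we may use it on the first set too, at the cost already computed.

Now fix one of the remaining classes of $x$ modulo $Q=\prod_{p\le w}p^k$. The $\vartheta_p$ with $p\le w$ are constant on it.

\emph{Step 2: the majorants.} The numbers $a_{l,d}/d$ sum to $1$, the set $\mathcal D$ is closed under taking divisors, and $a_{l,ed}\le\dd_{m_l-1}(e)a_{l,d}$. Consider a system $(\psi_i)$ as above, with $w$ large. The density of the $u$ with $d_i\mid\psi_i(u)$ for all $i$ is multiplicative in $(d_i)$. It equals $\prod1/d_i$ if the $d_i$ are pairwise coprime. At any $p>w$ it is at most $p^{-j-j'}$, where $j,j'$ are the two largest of the exponents $v_p(d_i)$.

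Remove from each $d_i$ its part composed of primes shared with another $d_{i'}$. This shows that the tuples that are not pairwise coprime contribute at most
\[
\prod_{p>w}(1+O(p^{-2}))-1\ll1/w
\]
to the mean of $\prod_i\nu_{l_i}(\psi_i(u))$. Hence, for bounded coefficients $c_{i,d}$ and small $\gamma$,
\begin{equation}\label{eq:linforms}
\text{the mean of }\prod_i\sum_{d\mid\psi_i(u)}c_{i,d}\,a_{l_i,d}\quad\text{is}\quad\prod_i\sum_{d}\frac{c_{i,d}\,a_{l_i,d}}d+O(1/w)+o(1)
\end{equation}
on every box with sides at least $B^{\varepsilon/4}$, where $d$ runs over $\mathcal D$. This is uniform in the constant terms, and it remains true if the linear parts are multiplied by $Q$.

The same computation bounds the mean of $\prod_l\nu_l(L_l(x))$ times the $p$-th term of \eqref{eq:Theta} by $O(p^{-2})$, for $w<p\le B^\gamma$. The terms with $p>B^\gamma$ contribute $B^{-\gamma+o(1)}$ by the divisor bound, because $0<|L_l|\ll R_l$ on $\mathfrak B$. So replacing $\Theta$ by $1$ changes the mean of $\Theta\prod_l(\nu_lg_l)(L_l(x))$ on our class by $O_\gamma(1/w)+o(1)$.

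\emph{Step 3: removing $g_l$.} Put
\[
\tilde\nu_l(N)=\sum_{d\in\mathcal D,\ d\mid N}a_{l,d}\,\mathfrak m(g_l,R_l/d),\qquad c_l=\sum_{d\in\mathcal D}\frac{a_{l,d}}d\,\mathfrak m(g_l,R_l/d).
\]
Let $N_0=\lceil B^{\varepsilon/2}\rceil$ and $Y=3KQN_0$. Since $g_l(dm)=g_l(m)$, we can apply Proposition~\ref{prop:nil} at the scales $R_l/d$ and $Y/d$, and average with the weights $a_{l,d}/d$. For every fixed nilmanifold, this gives
\begin{equation}\label{eq:orth}
\int_{|u|\asymp R_l}\sup_\phi\Big|\sum_{u<N\le u+Y}(\nu_lg_l-\tilde\nu_l)(N)\phi(N)\Big|^*\ddd u=o(R_lY).
\end{equation}

Up to $o(1)$, the mean over our class in $\mathfrak B$ is the mean of the values at $x'+Qu$, where $x'$ runs over this class in $\mathfrak B$ and $u\in[1,N_0]^2$. For each $x'$, the function
\[
\nu(n)=\frac1r\sum_l\nu_l(L_l(x')+Qn)
\]
is $(O(1/w),N_0)$-pseudorandom by \eqref{eq:linforms}. Up to a factor $O_\gamma(1)$, it majorizes $\nu_lg_l$ and $\tilde\nu_l$ at $L_l(x')+Qn$.

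Affine substitutions preserve polynomial sequences. So by \eqref{eq:orth}, the conclusion of (T) fails for each $\nu_lg_l-\tilde\nu_l$, except for a proportion $o(1)$ of the $x'$. These exceptional $x'$ contribute $o(1)$ by \eqref{eq:linforms}. Thus (T) lets us replace $\nu_lg_l$ by $\tilde\nu_l$, one factor at a time. By \eqref{eq:linforms}, the mean of $\prod_l(\nu_lg_l)(L_l(x))$ on our class is $\prod_lc_l+o_{w\to\infty}(1)$, uniformly in the class and in $k$.

\emph{Step 4: the main term.} We have $\prod_{p\le w}\int\vartheta_p\cdot\prod_lZ_l\ll\Lc^M$, uniformly in $w$. Summing over the classes, we find that the sum in the theorem is
\[
R_1R_2\prod_{p\le w}\int\vartheta_p\cdot\prod_lZ_lc_l,
\]
up to $R_1R_2\Lc^M$ times a quantity that vanishes in our iterated limit.

Step 1 in one variable, together with \eqref{eq:orth}, shows in the same sense that the mean of $f_l$ on $(R_l,2R_l]$ is $Z_lc_l\prod_{p\le w}(1-1/p)^{1-m_l}$. On the other hand, summing first over the largest $n_i$ shows that this mean is
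\[
\Lc^{m_l-1}\Big(\int_{\Delta_l}\exp\Big(-\sum_{i\in I_l}z_iy_i\Big)+o(1)\Big).
\]
Eliminating $Z_lc_l$ completes the proof.
\end{proof}

\section{Counting II: The main contribution}\label{sec:main}

We return to the setting of Section~\ref{sec:fibers} and prove Theorem~\ref{thm:half}. Call $P\in\Uc(\ZZ)\cap V_0(\QQ)$ \emph{admissible} if $H(P)\le B$ and $H_\ell(P)\ge1$. Such a point lies above a primitive vector $x$ with $x_2>0$. By \eqref{eq:mult}, it determines
\[
n=\Big(\prod_{p\notin S}\exp\lambda_{E,p}(P)\Big)_{E\in I}\in\Nc(x),\qquad a=\prod_{p\notin S}\exp\lambda_{\sigma,p}(P)\in\NN,
\]
with $a=1$ if $D\ne0$.

\subsection{Restricting the points}

Define
\[
\Xi(P)=1+\sum_{p\in S}\sum_{E\in\Ec}\lambda_{E,p}(P)+\sum_{E\in\Ec,\ E\not\subset D}\lambda_{E,\infty}(P).
\]
Let $l=l(x)$ minimize $|L_l(x)|$, and put $q(x)=\|x\|/|L_l(x)|$. The sum of $\lambda_{E,\infty}$ over the vertical $E$ is $\log q(x)+O(1)$. Set $\Upsilon_S(x)=\prod_{p\in S}\prod_j(1+v_p(L_j(x)))$ and
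\[
(w(x),\Upsilon(x))=\begin{cases}\big(q(x)\|x\|^{-2},\ \Upsilon_S(x)\big)&\text{if }l\in J,\\ \big(\|x\|^{-2},\ \Upsilon_S(x)(1+|\log q(x)|)\big)&\text{if }l\notin J.\end{cases}
\]

\begin{lemma}\label{lem:upper}
Admissible points above $x$ satisfy $H_\ell\ll Bw(x)$; in particular, $\|x\|\ll B$. The sum of $\Xi(P)$ over the admissible points with given $(x,n)$ is $O(Bw(x)\Upsilon(x)^{O(1)})$.
\end{lemma}

\begin{proof}
Fix $a$ and the integer parts of the $\lambda_{E,p}$ for $p\in S$. For the vertical $E$ there are $O(\Upsilon_S(x)^{O(1)})$ choices. This fixes $\varrho_\fin=\prod_p\varrho_p$ up to a bounded factor. By Lemmas~\ref{lem:disc} and~\ref{lem:good}, $t$ lies in $O(1)$ progressions with difference $\asymp1/\varrho_\fin$. If $H_\ell\le Y$, then $t$ also lies in $O(1)$ real intervals of length $O(Y/\varrho_\fin)$, by Lemma~\ref{lem:disc}. So there are $O(Y)$ points with $1\le H_\ell\le Y$. Moreover,
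\begin{equation}\label{eq:Hl}
H_\ell\asymp\frac{H\,H_D}{H_\sigma\|x\|^2}.
\end{equation}

Suppose that $D\ne0$. For $E\subset D$ and $p\in S$, the function $\lambda_{E,p}$ is bounded on $\Uc(\ZZ_p)$. Let $j$ be the integer part of $\sum_{E\not\subset D}\lambda_{E,\infty}$. By \eqref{eq:Hl}, we can take $Y\asymp Be^{-j}q(x)\|x\|^{-2}$. If $l\notin J$, then $j=\log q(x)+O(1)$. Summing over $j$ proves the claim.

Suppose that $D=0$. Fix also the integer parts of the $\lambda_{E,\infty}$, and let $j$ be the integer part of $\sum_{v\in S\cup\{\infty\}}\lambda_{\sigma,v}$. Then $H\asymp a^2H'$, with $H'$ independent of $a$, and we can take $Y\asymp aH'e^{-j}\|x\|^{-2}$. The sum over $a\ll(B/H')^{1/2}$ is $O(Be^{-j}\|x\|^{-2})$. Now sum over the fixed data.
\end{proof}

The number of $x$ with $Bw(x)\gg1$ is $O(B\Lc^{b-2})$, and a fixed smooth fiber contains $O(B)$ of the points being counted. So removing a curve, or enlarging $\Sigma$, does not affect Theorem~\ref{thm:half}, and we may assume that $V=V_0$. Also, $y(P)$ stays in a bounded set, as in the proof of Lemma~\ref{lem:eff}.

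\begin{lemma}\label{lem:restrict}
There are $O(B\Lc^{b-1})$ admissible points. For fixed $T\ge2$ and $\varepsilon>0$, all but $O((T^{-1}+\varepsilon+o(1))B\Lc^{b-1})$ of them satisfy
\begin{equation}\label{eq:restrict}
\Xi(P)\le T,\qquad H(P)>B/T,\qquad|L_{l(x)}(x)|\ge B^\varepsilon,
\end{equation}
and, if $J\ne\emptyset$, also $l(x)\in J$ and $q(x)\ge\Lc$.
\end{lemma}

\begin{proof}
We have $|\Nc(x)|\le\prod_j\dd_{m_j}(|L_j(x)|)$. Sum the bound of Lemma~\ref{lem:upper} over $\|x\|\asymp R$ and $|L_l(x)|\asymp R'$ using Lemma~\ref{lem:NT}. The result is $O(B\Lc^M)$ if $l\in J$, and $O(B\Lc^M(R'/R)^{1/2})$ otherwise.

Now sum over dyadic $R'\ll R\ll B$. This gives $\sum_P\Xi(P)\ll B\Lc^{b-1}$, as well as all claims that involve only $x$. The claim on $\Xi$ follows by Markov's inequality, and the claim on $H$ by replacing $B$ with $B/T$.
\end{proof}

\subsection{Summation over the base}

For a face $\Bb$, use the coordinates of \eqref{eq:tauB}, and number $\Sigma$ so that $L_1=x_1$ and $L_2=x_2$. Restrict $s$ to a compact subset of $\RR\setminus\Sigma$ if $J=\emptyset$, and to $0<|s|\ll1/\Lc$ if $\Bb$ is an edge. In both cases $w(x)\asymp1/|x_1x_2|$.

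Consider the following $b-1$ linear forms on $W_{\Bb}$:
\begin{itemize}
\item $y(F)$;
\item $y(E)$, for all but one $E$ in each $I_l$;
\item $\sum_{E\in I_1}y(E)$, if $\Bb$ is an edge.
\end{itemize}
Together with $u=y(\sigma)$, or $u=-y(E')$ for an edge of type (iii), they are integral coordinates on $W_{\Bb}$. The coefficient of $u$ in $y(h)$ equals $h_\sigma$ in all cases. So on the hyperplane $y(h)=1$, the Lebesgue measure in the first $b-1$ coordinates is $h_\sigma\mu_{\Bb}$.

Let $y(x,n)$ be the point of this hyperplane at which the listed forms take the values $\log x_2/\Lc$, $\log n_E/\Lc$, and $\log|x_1|/\Lc$, respectively. Let $\vartheta_S=\prod_{p\in S}\vartheta_p$ be supported where the $v_p(L_l(x))$, $p\in S$, are bounded. Then $y(x,n)(E)=\log n_E/\Lc+o(1)$ for every $E\in I$.

Let $\varphi$ be continuous with compact support in $\{\sum_{E\in I_1}y(E)>0\}$. Cut the range of $x$ into rectangles on which $x_1$ and $x_2$ vary by a factor close to $1$, and apply Theorem~\ref{thm:box}. The resulting Riemann sums give
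\begin{equation}\label{eq:base}
\sum_{x,n}\frac{\vartheta_S(x)\theta(n)\psi(s)}{|x_1x_2|}\varphi(y(x,n))
=\Big(\mathfrak S\,h_\sigma A(\psi)\int\varphi\ddd\mu_{\Bb}+o(1)\Big)\Lc^{b-1}.
\end{equation}
The integral is over the region where $y(E)\ge0$ for $E\in I$ and $\sum_{E\in I_1}y(E)\le y(F)$. If $J=\emptyset$, then $\psi$ is a continuous function on a compact interval in $\RR\setminus\Sigma$, and $A(\psi)=\int\psi(s)\ddd s/|s|$. For an edge, $\psi$ is constant and $A(\psi)=2\psi$, the factor $2$ coming from the sign of $x_1$.

Let $P$ satisfy the conditions of Lemma~\ref{lem:restrict}. Since $D$ is connected with normal crossings, there is a face $\Bb$, lying over $s_{l(x)}$ if it is an edge, such that $\lambda_{E,\infty}(P)=O_T(1)$ for all $E\notin\Bb$. For this face,
\begin{equation}\label{eq:ycompare}
y(P)=y(x,n)+o(1).
\end{equation}
By Lemma~\ref{lem:eff}, this point is within $o(1)$ of $\Pi_{\Bb}^\ell$. By Lemma~\ref{lem:upper} and \eqref{eq:base} with $\theta=1$, the number of such $P$ with $y(x,n)$ within $\eta$ of the boundary of $\Pi_{\Bb}^\ell$ in its hyperplane is $O_T((\eta+o(1))B\Lc^{b-1})$.

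The interior of $\Pi_{\Bb}^\ell$ is disjoint from the other polytopes. By a partition of unity, we may therefore assume that $\varphi\ge0$, that its support meets the hyperplane $y(h)=1$ of one $W_{\Bb}$ in a compact subset of the interior of $\Pi_{\Bb}^\ell$, and that it vanishes near the other polytopes. For the relevant $y=y(x,n)$, the numbers $y(\ell)$ and $y(E)$, for $E\in\Bb$ or $E\not\subset D$, are then bounded below by a positive constant.

\subsection{Counting in a fiber}

Cover the part of $\prod_{p\in S}(\Uc(\ZZ_p)\cap V_0(\QQ_p))$ allowed by $\Xi\le T$ with finitely many disjoint boxes $\Omega=\Omega_s\times\Omega_t$ contained in this product. We take $\Omega_s$ and $\Omega_t$ to be products of discs, so small that $H_S=\prod_{p\in S}H_p$ is constant on $\Omega$ up to a factor $1+O(\eta)$.

If $J=\emptyset$, restrict $s$ similarly to compact real intervals. If $D=0$, also restrict $t$ to compact intervals $\Omega_\infty$, with $H_\infty$ constant up to a factor $1+O(\eta)$ on each rectangle. Fix one box, and put
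\[
\vartheta_S(x)=1_{\Omega_s}(s)\prod_{p\in S}|x_2|_p^{-2},\qquad H^S(n)=\prod_{E\in I}n_E^{h_E}.
\]
Then $\prod_{p\notin S}H_p=a^{h_\sigma}H^S(n)$.

Fix $x$, $n$, and $a$, and let $\theta(n,a)$ be the product of the corresponding $\theta_p(e)$. The conditions of Lemma~\ref{lem:good} and the box $\Omega$ define a progression of rational numbers $t$, sifted by $O(1)$ classes at each prime dividing $a\prod n_E$. By \eqref{eq:radius} and inclusion--exclusion, the number of these $t$ in a real interval of length $Y$ is
\begin{equation}\label{eq:fiber}
Y\vol(\Omega_t)\,\frac{\vartheta_S(x)}{x_2^2}\,a^{h_\sigma-1}H^S(n)\,\theta(n,a)+O(B^{o(1)}).
\end{equation}

\subsubsection*{Integral points}

Let $D\ne0$, so that $a=1$, and write $\theta(n)=\theta(n,1)$. By \eqref{eq:ycompare}, the relevant points approach $Z_{\Bb}$, so $H_\infty\sim\kappa(s)|t|$. Up to factors $1+O(\eta)$, the condition $B/T<H\le B$ becomes
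\[
Y/T<|t|\le Y,\qquad Y=\frac B{\kappa(s)H_SH^S(n)}=B^{u+o(1)},
\]
where $u$ is the last coordinate of $y(x,n)$. Conversely, the charts (ii) and (iii) show that every such $t$ gives a point near $Z_{\Bb}$ satisfying \eqref{eq:ycompare}. Hence the condition $H_\ell\ge1$ is automatic.

Since $Bw(x)=B^{y(\ell)+o(1)}$, the error in \eqref{eq:fiber} is $o(Bw(x))$. So the number of points is
\begin{equation}\label{eq:count}
\Big(1-\frac1T+O(\eta)\Big)B\,\frac{\vol(\Omega_t)}{H_S}\cdot\frac{\vartheta_S(x)\theta(n)\psi(s)}{|x_1x_2|}+o(Bw(x)),
\end{equation}
with $\psi(s)=2|s|/\kappa(s)$.

\subsubsection*{Rational points}

Let $D=0$. Up to factors $1+O(\eta)$, the height condition is $a_0/\sqrt T<a\le a_0$, where
\[
a_0=\Big(\frac B{H_\infty H_SH^S(n)}\Big)^{1/2}=B^{y(\sigma)+o(1)}.
\]
Again $H_\ell\ge1$ is automatic. We sum \eqref{eq:fiber}, with $Y=\vol(\Omega_\infty)$, over the $a$ prime to $S$. The errors add up to $a_0B^{o(1)}$, which is $o(Bw(x))$ because $Bw(x)=B^{y(\sigma)+y(\ell)+o(1)}$.

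Write the multiplicities as $(e,j)\in\ZZ^I\times\ZZ$, with $j=e_\sigma$. For $j\ge1$, the value $\theta_p(e,j)$ is independent of $j$, and $\theta_p(0,1)-\theta_p(0,0)=-1/p$. So the function $a\mapsto\theta(n,a)$, extended by zero to the $a$ not prime to $S$, equals $1*c$ for a function $c$ with $\sum_{d\le z}|c(d)|\ll B^{o(1)}\log 2z$. It follows that
\[
\sum_{a\le a_0}a\,\theta(n,a)=\frac{a_0^2}2\prod_{p\in S}\Big(1-\frac1p\Big)\prod_{p\notin S}\theta_p^*(v_p(n))+O(a_0B^{o(1)}),
\]
where
\[
\theta_p^*(e)=\Big(1-\frac1p\Big)\sum_{j\ge0}\theta_p(e,j)p^{-j}.
\]
The $\theta_p^*$ satisfy the hypotheses of Section~\ref{sec:divisor}. Thus \eqref{eq:count} holds again, with $\theta(n)$ formed from the $\theta_p^*$, and with
\[
\psi(s)=\frac{|s|\vol(\Omega_\infty)}{2H_\infty}\prod_{p\in S}\Big(1-\frac1p\Big).
\]

\subsection{Completion of the proof}

Multiply \eqref{eq:count} by $\varphi(y(x,n))$ and sum using \eqref{eq:base}. By \eqref{eq:cone} for $p\in S$ and \eqref{eq:taup} for $p\notin S$, the number $\mathfrak S\vol(\Omega_t)/H_S$ equals, up to a factor $1+O(\eta)$,
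\[
\Big(\prod_{p\in S}\tau_p\Big)(\Omega)\ \prod_{p\in S}\Big(1-\frac1p\Big)^{M+1}\prod_{p\notin S}\Big(1-\frac1p\Big)^{\rk\Pic U}\tau_p(\Uc(\ZZ_p)).
\]
If $D\ne0$, then $M+1=\rk\Pic U$. If $D=0$, the missing factors $1-1/p$ for $p\in S$ are contained in $\psi$. Apart from these factors, $h_\sigma A(\psi)$ is the contribution of our real range to $\tau_{\Bb}$ in \eqref{eq:tauB}, again up to a factor $1+O(\eta)$.

Sum over the boxes and let $\eta\to0$. By Lemma~\ref{lem:restrict}, the points that were omitted, or that were included although they violate \eqref{eq:restrict}, change the result by $O((T^{-1}+\varepsilon)B\Lc^{b-1})$. As $T\to\infty$, the boxes exhaust the local spaces up to null sets. Letting $\varepsilon\to0$ and $T\to\infty$ gives the leading constant
\[
c_\fin\,\tau_{\Bb}\int_{\Pi_{\Bb}^\ell}\varphi\ddd\mu_{\Bb}.
\]
This proves Theorem~\ref{thm:half}. \qed

\end{document}
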